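\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theoreme}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\E}{\mathcal E}

\title{Endpoint local smoothing of Fourier integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Fourier integral operators satisfying the cinematic curvature condition in $2+1$ dimensions gain exactly $1/p$ derivatives, with no $\varepsilon$-loss, for every $4<p<\infty$. Both the gain and the range of $p$ are optimal. The proof combines the square function estimate for the cone with a new bound for tangencies within a one-dimensional family of wave fronts. In higher dimensions the same method removes the $\varepsilon$ from the best known local smoothing estimates, above their critical exponents.
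\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and background}
This paper treats the endpoint case of the local smoothing problem. Let $Y$ and $Z$ be smooth manifolds of dimensions $n\ge2$ and $n+1$, and let $\mathscr F\in I^{\sigma-1/4}(Z,Y;\mathscr C)$. As in \cite{MSS}, the canonical relation $\mathscr C$ satisfies the \emph{cinematic curvature condition} if
\begin{itemize}
\item its projections to $T^*Y\setminus0$ and to $Z$ are submersions, and
\item its image $\Gamma_z$ in each $T^*_zZ\setminus0$, a conic hypersurface, has $n-1$ nonvanishing principal curvatures at every point.
\end{itemize}
We call $\mathscr C$ \emph{convex} if these curvatures have the same sign, as they do for the wave equation on a Riemannian manifold. Put
\[
\bar s_p=(n-1)\Big(\frac12-\frac1p\Big),\qquad \sigma_p=-\bar s_p+\frac1p,\qquad q_n=\frac{2(n+1)}{n-1}.
\]
The problem, which goes back to Sogge \cite{So}, is to decide for which $\sigma$ and $2\le p<\infty$ one has
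\begin{equation}\label{main}
\|\mathscr Ff\|_{L^p_{\rm loc}(Z)}\le C\|f\|_{L^p_{\rm comp}(Y)}.
\end{equation}
The fixed-time estimates of \cite{SSS} allow $\sigma\le-\bar s_p$. A wave focusing at a point shows that one cannot go beyond $\sigma_p$.

For $n=2$ and $2\le p\le6$, Gao, Miao and Yang \cite{GMY} obtained a partial gain. At $p=4$ it reads $\sigma<-3/32$, against $\sigma<-1/8$ in \cite{MSS}. At present \eqref{main} is known for all $\sigma<\sigma_p$ in the following cases.
\begin{enumerate}
\item[(a)] $p\ge q_n$, by Beltran, Hickman and Sogge \cite[Theorem 1.2]{BHS}, after Wolff \cite{W00} and Bourgain and Demeter \cite{BD}.
\item[(b)] $n=2$ and $p\ge4$, by Gao, Liu, Miao and Xi \cite[Theorem 1.4]{GLMX}, after Guth, Wang and Zhang \cite{GWZ}.
\item[(c)] $n\ge3$, $\mathscr C$ convex and $p>p_*(n)$, by Gan, He, Li and Wu \cite{GHLW} for odd $n$ and X.~Wang \cite{Wa1} for even $n$. Here
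\[
p_*(n)=2+\frac8{3n-3}\quad(n\text{ odd}),\qquad p_*(n)=2+\frac8{3n-2-\frac4{n+1}}\quad(n\text{ even}).
\]
\item[(d)] The Euclidean wave equation and $p\ge 2n/(n-1)$, by the recent preprint \cite{OA}; see also the exposition \cite{Wa2}.
\end{enumerate}
Much less is known at $\sigma=\sigma_p$. Heo, Nazarov and Seeger \cite{HNS} reached this order for the Euclidean wave equation when $n\ge4$ and $p>2(n-1)/(n-3)$, and Lee and Seeger \cite{LS} extended their result to variable coefficients. For $n=2,3$ the endpoint has been open for every finite $p$, even in Euclidean space; see \cite[Remark 1.4]{GHLW}. Our main result settles the problem for $n=2$.

\begin{theoreme}\label{T1}
Let $\dim Z=3$ and $\dim Y=2$, and let $\mathscr F\in I^{\sigma-1/4}(Z,Y;\mathscr C)$, where $\mathscr C$ satisfies the cinematic curvature condition. Then \eqref{main} holds whenever
\[
4<p<\infty\qquad\text{and}\qquad\sigma\le\frac2p-\frac12 .
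\]
\end{theoreme}

For $2<p\le4$, (b) gives \eqref{main} when $\sigma<0$. The order $\sigma=0$ fails there for $e^{it\sqrt{-\Delta}}$: averaging in $t$ would make the multipliers $\widehat\zeta(\ld-|\xi|)$, $\zeta\in C_c^\infty(1,2)$, bounded on $L^p$ uniformly in $\ld$, which Fefferman's construction \cite{F} excludes. So the pairs $(p,\sigma)$ with $2\le p<\infty$ for which \eqref{main} holds throughout the class are now completely determined.

\begin{theoreme}\label{T2}
Let $n\ge3$ and let $\mathscr C$ satisfy the cinematic curvature condition.
\begin{enumerate}
\item[(i)] If $q_n<p<\infty$, then \eqref{main} holds for $\sigma\le\sigma_p$.
\item[(ii)] If $\mathscr C$ is convex, the same is true for $p_*(n)<p<\infty$.
\item[(iii)] If $2n/(n-1)<p<\infty$, then
$\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^n\times[1,2])}\le C\|f\|_{L^p_{\bar s_p-1/p}(\R^n)}$.
\end{enumerate}
\end{theoreme}

Theorem \ref{T1} and part (i) rely only on published results. Part (ii) takes as input the preprints \cite{GHLW,Wa1}, and part (iii) the preprints \cite{OA,Te}.

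Two consequences of Theorem \ref{T1} follow by composing with elliptic pseudodifferential operators.

\begin{corollary}
Let $u$ solve the wave equation on a compact Riemannian surface $M$ without boundary, with data $(u_0,u_1)$, and let $I$ be a compact interval. For $4<p<\infty$ and $s\in\R$,
\[
\|u\|_{L^p_{s-1/2+2/p}(M\times I)}\le C\big(\|u_0\|_{L^p_s(M)}+\|u_1\|_{L^p_{s-1}(M)}\big).
\]
\end{corollary}

\begin{corollary}
Let $Af(x,t)$ be a compactly supported smooth average of $f$ over plane curves $\Sigma_{x,t}$ satisfying the rotational and cinematic curvature conditions of \cite{So}, for instance circles. Then $A$ maps $L^p(\R^2)$ to $L^p_{2/p}(\R^3)$ for $4<p<\infty$.
\end{corollary}

\subsection{Tangencies and an overview of the proof}
Fix a frequency $\ld$ and a level $\alpha$, measured relative to the largest value that bounded data can produce. A loss of $\ld^\e$ is harmless if $\alpha$ is less than a small negative power of $\ld$. The task is therefore to replace $\ld^\e$ by $\alpha^{-\e}$. As in Tao's $\e$-removal argument \cite{Tao}, we use the known estimates only on cubes whose side $D$, in wavelengths, is a power of $1/\alpha$. As in \cite{HNS}, we may assume that the level set is at most one-dimensional at every scale.

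One must then show that different cubes draw on different parts of the data. For $n\ge4$ the decay of the wave kernel does this in \cite{HNS}, but for $n=2,3$ it is too slow. We argue geometrically instead. Two points can share a wave packet only if their wave fronts are tangent. Proposition \ref{tan} says that, in a one-dimensional family, a typical front is tangent to distant fronts in only a small set of directions. In the plane, Wolff's bound \cite{W97,W00} of about $\Lambda^{3/2}$ tangency rectangles for $\Lambda$ curves is exactly borderline for this purpose, and we need to gain a power over it. For well-spaced circles a gain was obtained by Maldague and Ortiz \cite{MO}.

Section \ref{S3} proves the tangency estimate. It uses a high-low decomposition in the spirit of \cite{GSW}, and it counts tangencies by lenses, as do Pramanik, Yang and Zahl \cite{PYZ}. Section \ref{S4} deduces that the wave packet energy attached to the level set is monotone in the scale, up to summable errors, and removes the $\e$. Section \ref{S5} supplies the estimate on a single cube, by a variant of the square function and Kakeya argument of \cite{MSS}. Section \ref{S6} sums the frequencies, following \cite{PRS,LS}. Section \ref{S7} completes the proof of Theorem \ref{T2}.

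\subsection*{Notations}
We write $m=n-1$. The exponent $\e>0$ is arbitrarily small and $N$ is arbitrarily large; implicit constants may depend on both. Cardinality is denoted by $\#$. For a function of one variable, $\psi_r=r^{-1}\psi(\cdot/r)$. Convolution of a function of $(\theta,s)\in\R^m\times\R$ with $\psi_r$ is taken in $s$, and \emph{spectrum} refers to the Fourier transform in $s$.

\section{Preliminaries and reductions}
\subsection{Normalization of the phase function}
Locally and modulo a smoothing operator, $\mathscr F$ is a finite sum of operators
\begin{equation}\label{local}
f\mapsto\int e^{i\phi(z,\eta)}b(z,\eta)\widehat f(\eta)\dif\eta ,
\end{equation}
with $b\in S^\sigma$ and $\phi$ homogeneous of degree one in $\eta$; see \cite{MSS,BHS}. Write $\eta=\rho(\theta,1)$ and $h(z,\theta)=\phi(z,(\theta,1))$. We may assume that $b$ is supported where $z\in B$, $\rho\ge1$ and $\theta\in\frac14\Theta$. Here $B\subset\R^{n+1}$ and $\Theta\subset\R^m$ are balls as small as we please, and $\Theta$ is centered at the origin.

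The curvature condition says that the $n$ vectors $\nabla_zh,\partial_{\theta_i}\nabla_zh$ are independent and that, if $v$ is their unit normal, the matrix $(v\cdot\partial_{\theta_i}\partial_{\theta_j}\nabla_zh)$ is invertible. We make $\nabla_zh$ and its first two $\theta$-derivatives nearly constant on $B^*\times4\Theta$, where $B^*$ is a large fixed dilate of $B$. Then $g=h(z,\cdot)-h(z',\cdot)$ satisfies $|\partial^\mu g|\lesssim_\mu|z-z'|$, and
\begin{equation}\label{G}
|g|+|\nabla g|\le c|z-z'|\ \text{somewhere}\ \Longrightarrow\ |\nabla g(\theta)-\nabla g(\theta')|\ge c|z-z'||\theta-\theta'|\ \text{on }4\Theta .
\end{equation}
Indeed, the hypothesis forces $z-z'$ to be nearly parallel to $v$. If $m=1$ and $z\ne z'$, it follows from Rolle's theorem that $g$ has at most two zeros.

For a large dyadic $\ld$ and $z\in\ld B$, set $h_z(\theta)=\ld h(z/\ld,\theta)$ and
\[
Tf(z)=\int e^{i\rho h_z(\theta)}a(\eta)\widehat f(\eta)\dif\eta ,
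\]
where $a$ is smooth and supported in $\{\theta\in\frac12\Theta,\ \frac14\le\rho\le4\}$. After rescaling, each of (a)--(d) gives, in its own range,
\begin{equation}\tag{LS$_p$}
\|Tf\|_{L^p(\ld B)}\lesssim\ld^{\bar s_p+\e}\|f\|_p .
\end{equation}
For $f\in L^2$ define $G(\theta,s)=\int e^{i\rho s}(a\widehat f)(\rho(\theta,1))\rho^m\dif\rho$. Then
\begin{equation}\label{TG}
Tf(z)=\int G(\theta,h_z(\theta))\dif\theta,\qquad\|G\|_2\lesssim\|f\|_2 .
\end{equation}

\subsection{Kernel estimates}
\begin{lemma}\label{ibp}
Let $w,A\ge1$. Let $b(\theta,\rho)$ be supported in $\{|\theta-\theta_0|\le1/w,\ \frac18\le\rho\le8\}$, with $|\partial_\rho^j\partial_\theta^\mu b|\lesssim w^{|\mu|}$. Suppose that $|\partial^\mu g|\lesssim Aw^2$ for $|\mu|\ge2$, and put $\Delta=|g(\theta_0)|+|\nabla g(\theta_0)|/w$. Then $\iint e^{i\rho g(\theta)}b\dif\theta\dif\rho$ is $O(w^{-m})$, and it is $O(w^{-m}\Delta^{-N})$ if $\Delta\ge CA$.
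\end{lemma}
\begin{proof}
Rescale $\theta-\theta_0$ by $w$. Integrate by parts in $\theta$ if $|\nabla g(\theta_0)|/w\ge\Delta/4$, and in $\rho$ otherwise.
\end{proof}

The next lemma comes from the decomposition of Seeger, Sogge and Stein \cite{SSS}.

\begin{lemma}\label{ker}
Suppose that $\|f\|_\infty\le\ld^{-m/2}$.
\begin{enumerate}
\item[(a)] Let $b(\theta)$ be supported in a ball of radius $\varsigma\ge\ld^{-1/2}$, with $|\partial^\mu b|\lesssim\ld^{|\mu|/2}$, and let $|\partial^\mu k|\lesssim\ld$ for $|\mu|\ge2$. Then
\begin{equation}\label{B}
\Big|\int b(\theta)G(\theta,k(\theta))\dif\theta\Big|\lesssim\varsigma^m .
\end{equation}
In particular $|Tf|\lesssim1$.
\item[(b)] For $z_0\in\ld B$ and $1\le r\lesssim\ld$ there is a set $\mathcal N\subset\R^n$, independent of $a$ and $f$, such that $|\mathcal N|\lesssim r\ld^m$ and $|T(f1_{\mathcal N^c})(z)|\lesssim r^{-N}$ for $|z-z_0|\le r$.
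\end{enumerate}
\end{lemma}
\begin{proof}
Cut $b$ into $O(\varsigma^m\ld^{m/2})$ pieces supported in balls of radius $\ld^{-1/2}$ and centers $\theta_\nu$. Write $y=(y',y_n)$. By Lemma \ref{ibp}, the $\nu$th piece integrates $f$ against a kernel bounded by
\[
C\ld^{-m/2}\big(1+|k(\theta_\nu)-y\cdot(\theta_\nu,1)|+\ld^{-1/2}|\nabla k(\theta_\nu)-y'|\big)^{-N}.
\]
This kernel has $L^1$ norm $O(1)$, which proves (a). For (b), take
\[
\mathcal N=\bigcup_{\theta\in\Theta}\big\{y:\ |h_{z_0}(\theta)-y\cdot(\theta,1)|\le Cr,\ |\nabla h_{z_0}(\theta)-y'|\le C(r\ld)^{1/2}\big\}.
\]
Covering $\Theta$ by balls of radius $(r/\ld)^{1/2}$ gives $|\mathcal N|\lesssim r\ld^m$. If $k=h_z$ and $y\notin\mathcal N$, the expression in parentheses above is at least $r^{1/2}$.
\end{proof}

We call $G\in L^2$ \emph{admissible} if it is supported in $\theta\in\frac12\Theta$, has spectrum in $[\frac14,4]$ and satisfies \eqref{B}. If $G$ is admissible, so is $G(\theta,s+h_z(\theta))$.

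\subsection{A Radon transform}
Fix $\chi\in C_c^\infty(3\Theta)$ with $0\le\chi\le1$ and $\chi=1$ on $2\Theta$, and fix a large dimensional constant $C_n$. For $z_0\in B$, $0<\ell\le\operatorname{diam}B$ and $|x|\le2C_n$, put
\begin{equation}\label{H}
H_x(\theta)=\ell^{-1}\big(h(z_0+\ell x,\theta)-h(z_0,\theta)\big).
\end{equation}
For $\ell=0$ put $H_x=x\cdot\gamma$, where $\gamma=\nabla_zh(z_0,\cdot)$. The differences $H_x-H_{x'}$ obey \eqref{G}, with $|x-x'|$ in place of $|z-z'|$.

Operators with phase $\rho(h(z,\theta)-s)$, acting on functions of $(\theta,s)$, satisfy the cinematic curvature condition, with the same cones $\Gamma_z$ as $\mathscr F$.

\begin{lemma}\label{radon}
Suppose that \eqref{main} holds for these operators whenever $\sigma<\sigma_p$. This is so if $p=q_n$, and if $n=2$ and $p=4$. Let $\widehat\psi\in C_c^\infty(\R\setminus0)$, let $r\le1$ be dyadic, and let $J$ run over the dyadic cubes of side $r$ that meet $\{|x|\le C_n\}$. Then, uniformly in $z_0$ and $\ell\ge0$,
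\begin{equation}\label{R1}
\sum_J\sup_{x\in J}\Big|\int\chi(\theta)(g*\psi_r)(\theta,H_x(\theta))\dif\theta\Big|^p\lesssim r^{-1-\e}\|g\|_p^p .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal R_rg(z)=\int\chi\,(g*\psi_r)(\theta,h(z,\theta))\dif\theta$. For fixed $t$, the operators $r^{-t}\mathcal R_r$ form a bounded subset of $I^{t-m/2-1/4}$, and large $|s|$ contributes $O(r^N)$. Hence $\mathcal R_r$ has $L^p$ norm $O(r^{n/p-\e})$, and so does $(r\partial_z)^\mu\mathcal R_r$. By Sobolev embedding, the sum of $\sup|\mathcal R_rg|^p$ over cubes of side about $r$ is $O(r^{-1-\e}\|g\|_p^p)$.

The integral in \eqref{R1} equals $\mathcal R_{\ell r}\tilde g(z_0+\ell x)$, where $\tilde g(\theta,s)=g(\theta,(s-h(z_0,\theta))/\ell)$. This proves \eqref{R1} with the loss $(\ell r)^{-\e}$, which suffices if $\ell\ge\ell_0:=r^{n+3}\operatorname{diam}B$. If $\ell<\ell_0$, replace $\ell$ by $\ell_0$. This changes $H_x$ by $O(\ell_0)$ and the integral by $O(\ell_0r^{-2}\|g\|_p)$, an acceptable error.
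\end{proof}

We use two other forms of \eqref{R1}. By duality, every finite set $S\subset\{|x|\le C_n\}$ satisfies
\begin{equation}\label{R2}
\Big\|\sum_{x\in S}\chi(\theta)\psi_r(s-H_x(\theta))\Big\|_{p'}\lesssim r^{-\e}\Big(\max_J\frac{\#(S\cap J)}r\Big)^{1/p}(\#S)^{1/p'} .
\end{equation}
Next, define
\[
Xg(x)=\int\chi(\theta)g(\theta,x\cdot\gamma(\theta))\dif\theta,\qquad x\in\R^{n+1}.
\]
Taking $\ell=0$ and rescaling gives, for $D\ge1$ and $g$ with spectrum in $[\frac18,8]$,
\begin{equation}\label{R3}
\|Xg\|_{L^p(B(0,D))}\lesssim D^\e\|g\|_p .
\end{equation}

\subsection{Wave packets}
Fix a real $\varphi\in C_c^\infty(B(0,1))$ with $\|\varphi\|_2=1$. From now on let $\widehat\psi(\rho)=(\rho/2\pi)^{m/2}\zeta(\rho)$, where $\zeta\in C_c^\infty(\frac18,8)$, $0\le\zeta\le1$, and $\zeta=1$ on $[\frac14,4]$.

Let $d\le\ld$ be large, let $w=d^{1/2}$, and let the \emph{reference function} $k$ be $0$ or some $h_z$. For $\omega=(\theta_0,s_0,\xi_0)\in\Theta\times\R\times\R^m$, let $k_\omega$ differ from $k$ by an affine function and satisfy $k_\omega(\theta_0)=s_0$ and $\nabla k_\omega(\theta_0)=\xi_0$. Define
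\[
\Psi_\omega(\theta,s)=w^{m/2}\varphi(w(\theta-\theta_0))\,\psi(s-k_\omega(\theta)),\qquad Wg(\omega)=\langle g,\Psi_\omega\rangle .
\]
Plancherel's theorem in $s_0$ and then in $\xi_0$ shows that $W$ is a contraction from $L^2$ to $L^2(\mathrm d\omega)$. Together with \eqref{B}, it also shows that every admissible $G$ satisfies
\begin{equation}\label{W}
G=W^*WG,\qquad|WG|\lesssim d^{-m/4}.
\end{equation}

We need a local estimate that survives the deletion of wave packets. Take $k=0$ and $d=D\le\ld^{1/4}$. For admissible $G$ and measurable $\Omega\subset\{|s_0|+|\xi_0|\le CD\}$, put $G_\Omega=W^*(1_\Omega WG)$. The estimate is
\begin{equation}\tag{M$_p$}
\|XG_\Omega\|_{L^p(B(0,CD))}^p\lesssim D^\e\int_\Omega|WG|^2+D^{-N},
\end{equation}
for each fixed $C$, uniformly in $z_0$, $\ld$, $G$ and $\Omega$.

\begin{proposition}\label{removal}
Let $2<p_0<\infty$, and suppose that $({\rm LS}_{p_0})$ and $({\rm M}_{p_0})$ hold. Then
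\[
\|Tf\|_{L^p(\ld B)}\lesssim\ld^{\bar s_p}\|f\|_p\qquad\text{for all }p>p_0 .
\]
\end{proposition}

\section{Counting tangencies}\label{S3}
Subsets of $P\times\Theta$, with $P$ finite, are measured by the product of counting measure and Lebesgue measure.

\begin{proposition}\label{tan}
There is $\beta=\beta(n)>0$ with the following property. Let $H$ be as in \eqref{H} and let $0<\delta<1$. Let $P,P'\subset\{|x|\le C_n\}$ be finite sets with $\operatorname{dist}(P,P')\ge1$, such that every ball of radius $r\ge\delta$ contains at most $\delta^{-\beta}r/\delta$ points of $P\cup P'$. Call $x'\in P'$ a \emph{partner} of $(x,\theta)\in P\times\Theta$ if
\[
|H_x(\theta)-H_{x'}(\theta)|\le\delta,\qquad|\nabla H_x(\theta)-\nabla H_{x'}(\theta)|\le\delta^{1/2}.
\]
Then the pairs that have a partner form a set of measure $O(\delta^\beta(\#P+\#P'))$.
\end{proposition}

For $n=2$ we use the following theorem. A family of \emph{pseudo-circles} is a family of Jordan curves in the plane, any two of which meet at most twice and cross wherever they meet.

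\begin{theorem}[Marcus and Tardos \cite{MT}]\label{mt}
Any $K\ge2$ pseudo-circles can be cut at $O(K^{3/2}\log K)$ points into arcs, any two of which cross at most once.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{tan}]
We may assume that $\delta$ is small. Put $\Lambda=\#P+\#P'$, $p=q_n$ and $q=p'$. Let $C_0$ be a large constant, to be fixed in Step 5. Choose Schwartz functions $\Phi$ and $\Phi^+\ge0$ on $\R$ as follows: $\widehat\Phi\in C_c^\infty$ equals $1$ on $[-1,1]$, $\widehat{\Phi^+}$ is supported in $[-1,1]$, and $\Phi^+\ge1$ on $[-C_0,C_0]$. Set
\[
F^S_r(\theta,s)=\sum_{x\in S}\chi(\theta)\Phi_r(s-H_x(\theta)).
\]
Since $\Phi_r^+*\Phi_r=\Phi_r^+$, for $\theta\in\Theta$ we have
\begin{equation}\label{count}
\#\{x\in S:|H_x(\theta)-s|\le C_0r\}\le r\,(\Phi^+_r*F^S_r)(\theta,s).
\end{equation}
The differences $F^S_r-F^S_{2r}$ are controlled by \eqref{R2}.

\subsubsection*{Step 1. Regular pairs}
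Let $\mathbf m_r(x,\theta)$ be the number of $x''\in P\cup P'$ with $|H_x(\theta)-H_{x''}(\theta)|\le r$. Telescoping from $r$ to $1$ and using \eqref{R2} gives $\|F_r^{P\cup P'}\|_q^q\lesssim\delta^{-2\beta}\delta^{1-q}\Lambda$ for dyadic $r\in[\delta,1]$. By \eqref{count},
\[
\sum_{x\in P}\int_\Theta\mathbf m_r(x,\theta)^{q-1}\dif\theta\lesssim r^{-1}\big\|r\,\Phi_r^+*F_r^{P\cup P'}\big\|_q^q\lesssim\delta^{-2\beta}(r/\delta)^{q-1}\Lambda .
\]
This is a form of Wolff's maximal theorem. Put $M=\delta^{-4\beta/(q-1)}$, and call $(x,\theta)$ \emph{regular} if
\begin{equation}\label{reg}
\mathbf m_r(x,\theta)\le Mr/\delta\qquad\text{for all }r\ge\delta .
\end{equation}
By Chebyshev's inequality, the other pairs have measure $O(\delta^\beta\Lambda)$. From now on we consider only regular pairs.

\subsubsection*{Step 2. Heavy partners}
Let $r_*$ be the least dyadic number with $r_*^{24(n+1)}\ge\delta$. Let $n_r(x')$ be the number of points of $P'$ in the dyadic cube of side $r$ containing $x'$. For dyadic $r\in[\delta^{1/2},r_*]$, call this cube, and its points, \emph{$r$-heavy} if $n_r(x')\ge r^{4/3}/\delta$.

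Fix $r$, a point $x\in P$, and a cube $I$ of side $r^{1/2}$ in the $\theta$-space containing some $\theta_0$ with $(x,\theta_0)$ regular. Suppose that an $r$-heavy cube contains a partner of $(x,\theta)$ for some $\theta\in I$. By Taylor's formula, all its points are counted in $\mathbf m_{Cr}(x,\theta_0)$. So there are $O(Mr^{-1/3})$ such cubes.

Each of them serves a set of $\theta$ of diameter $O(r)$. Indeed, if $x'$ is one partner in the cube, then $|\nabla(H_x-H_{x'})|\lesssim r$ on that set, and \eqref{G} applies. The total measure of these $\theta\in I$ is thus $O(Mr^{m-1/3})=O(Mr^{1/6}|I|)$. Summing over $I$, $x$ and $r$, the regular pairs with a heavy partner have measure $O(Mr_*^{1/6}\Lambda)$.

\subsubsection*{Step 3. Choice of a scale}
Consider the points $x'\in P'$ that are not $r$-heavy for any $r$. Those with $n_{r_*}(x')\le r_*^{n+2}/\delta$ form a set $S_0$ with $\#S_0\lesssim r_*/\delta$. For each remaining $x'$, let $r_1(x')$ maximize $r^{-7/6}n_r(x')$ over dyadic $r\in[\delta^{1/2},r_*]$. The maximum lies between $r_*^{n+1}/\delta$ and $r_1(x')^{1/6}/\delta$. Hence $r_1(x')\ge\delta^{1/4}$.

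Fix a value $r_1$ and let $S=\{x':r_1(x')=r_1\}$. Put $r=r_1^2\ge\delta^{1/2}$, and take a dyadic $r_0\approx r_1^{3/2}$. Let $Q$ be a dyadic cube of side $r_1$. By the choice of $r_1$, each dyadic subcube of side $t\in[r,r_0]$ contains at most $(t/r_1)^{7/6}\#(P'\cap Q)$ points of $S$.

Moreover, $F^{S\cap Q}_t-F^{S\cap Q}_{2t}$ is concentrated in the $Cr_1$-neighborhood of a single graph. The rest has $L^1$ norm $O((t/r_1)^N\#(S\cap Q))$. H\"older's inequality and \eqref{R2} therefore give
\[
\|F^{S\cap Q}_t-F^{S\cap Q}_{2t}\|_1\lesssim\delta^{-\beta}(t/r_1)^{1/(6p)}\#(P'\cap Q).
\]
Summing over $t$ and $Q$, we obtain
\begin{equation}\label{high}
\sum_Q\|F_r^{S\cap Q}-F_{r_0}^{S\cap Q}\|_1\lesssim\delta^{-\beta}r_1^{1/(12p)}\Lambda .
\end{equation}

\subsubsection*{Step 4. Most planks are light}
For these $S$ and $r$, define
\[
\mathbf n(x,\theta)=\#\big\{x'\in S:\ |H_x-H_{x'}|(\theta)\le C_0r,\ \ |\nabla(H_x-H_{x'})(\theta)|\le C_0r^{1/2}\big\}.
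\]
Apply \eqref{count} to $S\cap Q$ for each cube $Q$ that contains a point counted here, and write $F_r=(F_r-F_{r_0})+F_{r_0}$. This gives $\mathbf n\lesssim\mathbf n_1+\mathbf n_2$, where
\begin{align*}
\mathbf n_1(x,\theta)&=r\sum_Q\big(\Phi_r^+*|F_r^{S\cap Q}-F_{r_0}^{S\cap Q}|\big)(\theta,H_x(\theta)),\\
\mathbf n_2(x,\theta)&=\frac r{r_0}\sum_{x'\in S}1_{\{|\nabla(H_x-H_{x'})(\theta)|\le Cr_1\}}\Big(1+\frac{|H_x-H_{x'}|(\theta)}{r_0}\Big)^{-N}.
\end{align*}

For fixed $\theta$, any interval of length $r$ contains $H_x(\theta)$ for at most $Mr/\delta$ points $x$ with $(x,\theta)$ regular. By \eqref{high}, the integral of $\mathbf n_1$ over the regular pairs is $O(M\delta^{-\beta}r_1^{1/(12p)}(r/\delta)\Lambda)$.

To treat $\mathbf n_2$, fix $x$ and a cube $I$ of side $r_0^{1/2}$ containing some $\theta_0$ with $(x,\theta_0)$ regular. Let $g=H_x-H_{x'}$. If the indicator function is nonzero somewhere on $I$, then $g$ varies by $O(r_0)$ on $I$. If also $|g(\theta_0)|\le c/2$, then \eqref{G} shows that the indicator is supported in a set of measure $O(r_1^m)$. Each term with $|g(\theta_0)|>c/2$ is $O(r_0^N)$. Summing over $x'$ by means of \eqref{reg}, we get
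\[
\int_I\mathbf n_2(x,\theta)\dif\theta\lesssim\frac r{r_0}\,r_1^m\,\frac{Mr_0}\delta\approx M r_1^{m/4}\,\frac r\delta\,|I| .
\]

Put $\nu=r_*^{1/(24p)}$. By Chebyshev's inequality, the regular pairs with $\mathbf n>\nu r/\delta$ have measure $O(M\delta^{-\beta}\nu\Lambda)$. For the set $S_0$ we define $\mathbf n$ in the same way, with $r=1$. Then $\mathbf n\le\#S_0\le\nu r/\delta$ for every pair.

\subsubsection*{Step 5. Light planks carry few tangencies}
Let $(S,r)$ be as in Step 3, or equal to $(S_0,1)$. Let $\mathcal X$ be the set of regular pairs that have a partner in $S$ and satisfy $\mathbf n\le\nu r/\delta$. We claim that
\begin{equation}\label{light}
|\mathcal X|\lesssim M\nu^{1/2}\log(1/\delta)\,\Lambda .
\end{equation}

Suppose first that $m\ge2$. Let $I$ be a cube of side $r^{1/2}$, and let $(x,\theta_0)\in\mathcal X$ with $\theta_0\in I$. If $C_0$ is large, all partners in $S$ of pairs $(x,\theta)$ with $\theta\in I$ are counted in $\mathbf n(x,\theta_0)$. By \eqref{G}, each serves a set of measure $O(\delta^{m/2})$. Since $\nu(r/\delta)\delta^{m/2}\le\nu|I|$, the claim follows.

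Now let $m=1$. Consider triples $(x,x',\theta)$ such that $(x,\theta)\in\mathcal X$ and $x'\in S$ is a partner of it. Let $\mathcal L$ be a maximal family of triples in which any two that share $x$ or $x'$ have values of $\theta$ more than $2C_1\delta^{1/2}$ apart. Here $C_1$ is a large constant. By maximality, for each $(x,\theta)\in\mathcal X$ there is $(\tilde x,\tilde x',\tilde\theta)\in\mathcal L$ with $|\theta-\tilde\theta|\le2C_1\delta^{1/2}$ and $|H_x-H_{\tilde x}|(\tilde\theta)\lesssim\delta$. By \eqref{reg},
\begin{equation}\label{XL}
|\mathcal X|\lesssim M\delta^{1/2}\#\mathcal L .
\end{equation}

We next show that any $K$ points of $P$ and $K$ points of $S$ span $O(K^{3/2}\log2K)$ triples of $\mathcal L$. Choose a unit vector $e$ with $e\cdot\nabla_zh\ge c$ on $B^*\times4\Theta$, and replace each $x'$ by the two points $x'\pm C\delta e$. For a triple $(x,x',\theta)$, \eqref{G} gives $|H_x''-H_{x'}''|\ge c$. Hence the graph of $H_x$ crosses that of one of $H_{x'\pm C\delta e}$ twice within distance $C_1\delta^{1/2}$ of $\theta$.

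After a small generic perturbation of the points, these crossings persist, all intersections are transversal, and the values at each endpoint of $2\Theta$ are distinct. Any two graphs cross at most twice over $2\Theta$. Regard $2\Theta$ as an arc of a circle, and extend each function linearly over the complementary arc. This adds a crossing only for pairs that crossed exactly once. The polar graphs of the exponentials of these functions are therefore pseudo-circles.

Apply Theorem \ref{mt}. For each triple, one of its two curves is cut within distance $C_1\delta^{1/2}$ of $\theta$. By the definition of $\mathcal L$, different triples give different cuts. This proves the bound.

Finally, divide $\Theta$ into intervals $I$ of length about $r^{1/2}$ and centers $\theta_I$, and tile the plane by $r\times r^{1/2}$ rectangles $U$. Assign a triple to $(I,U)$ if $\theta\in I$ and $(H_x,H_x')(\theta_I)\in U$. Then $(H_{x'},H_{x'}')(\theta_I)\in CU$. Let $a_U$ count the $x\in P$ with $(H_x,H_x')(\theta_I)\in U$, and let $b_U$ count the $x'\in S$ with $(H_{x'},H_{x'}')(\theta_I)\in CU$.

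If $C_0$ is large and some triple is assigned to $(I,U)$, then $1\le b_U\le\mathbf n(x,\theta)\le\nu r/\delta$. Split the $a_U$ points into groups of at most $b_U$. The preceding bound shows that $(I,U)$ receives $O((a_U+b_U)(\nu r/\delta)^{1/2}\log(1/\delta))$ triples. For each $I$ we have $\sum_U(a_U+b_U)\lesssim\Lambda$. Thus
\[
\#\mathcal L\lesssim\nu^{1/2}\delta^{-1/2}\log(1/\delta)\Lambda,
\]
and \eqref{XL} gives \eqref{light}.

\smallskip
There are $O(\log(1/\delta))$ sets $S$. Altogether, the pairs with a partner have measure at most a constant times
\[
\big(\delta^\beta+Mr_*^{1/6}+M\delta^{-\beta}\nu^{1/2}\log^2(1/\delta)\big)\Lambda .
\]
The numbers $r_*$ and $\nu$ are comparable to positive powers of $\delta$ that do not depend on $\beta$. It remains to take $\beta$ small.
\end{proof}

\section{Use of the tangency estimate}\label{S4}
We now prove Proposition \ref{removal}. Put $\kappa=\beta/(10(n+2))$. Call $P\subset\ld B$ a \emph{$u$-set} if it is $1$-separated and every ball of radius $r\ge1$ contains at most $ur$ of its points. For $z\in\ld B$ and $d\le\ld$, let
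\[
\Omega_d(z)=\big\{\omega:\ |s_0-h_z(\theta_0)|\le d^{2\kappa},\ |\xi_0-\nabla h_z(\theta_0)|\le d^{1/2+\kappa}\big\}.
\]
Given a finite set $P_1$ and a cube $Q$ of side $d$ that meets it, fix $z_Q\in P_1\cap Q$. Let $W_Q$ be the wave packet transform at scale $d$ with reference function $h_{z_Q}$. Define
\[
\Omega_{d'}(Q)=\bigcup_{z\in P_1\cap Q}\Omega_{d'}(z),\qquad\E(Q)=\int_{\Omega_d(Q)}|W_QG|^2 .
\]
Cubes that miss $P_1$ are ignored.

\begin{lemma}\label{energy}
Let $G$ be admissible, let $P$ be a $u$-set, and let $D$ be a large dyadic number with $u^{1/\kappa}\le D\le\ld$. Then there are a set $P_1\subset P$ with $\#P_1\ge\#P/2$ and a grid of cubes $Q$ of side $D$ such that
\[
\sum_Q\E(Q)\lesssim\|G\|_2^2+D^{-\kappa}\#P .
\]
\end{lemma}
\begin{proof}
As in \cite{NTV}, translate the dyadic grid at random. Discard $z\in P$ if, for some dyadic $d\in[D,\ld]$, it lies within $d^{1-\kappa}$ of the boundary of its cube of side $d$. This has probability $O(D^{-\kappa})$, so some translate keeps a set $P_1$ with $\#P_1\ge\#P/2$.

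Let $\E_d$ be the sum of $\E(Q)$ over the cubes of side $d$. Only $O(1)$ cubes of side $\ld$ meet $\ld B$, so $\E_\ld\lesssim\|G\|_2^2$. It therefore suffices to prove that
\begin{equation}\label{mono}
\E_d\le\E_{2d}+Cd^{-\kappa}\#P,\qquad D\le d<\ld .
\end{equation}
It is essential that the coefficient of $\E_{2d}$ is exactly $1$.

Let $Q$ have side $d$ and parent $Q'$, and denote the corresponding packets by $\Psi$ and $\Psi'$. Take $z\in P_1\cap Q$, $\omega\in\Omega_d(z)$ and $\omega'\notin\Omega_{2d}(z)$. The product $\langle\Psi'_{\omega'},\Psi_\omega\rangle$ vanishes unless $|\theta_0'-\theta_0|\le2d^{-1/2}$. In that case Taylor's formula gives, at $\theta_0'$,
\[
|k_\omega-h_z|\le d^{2\kappa}+Cd^\kappa,\qquad|\nabla(k_\omega-h_z)|\le d^{1/2+\kappa}+Cd^{1/2}.
\]
So Lemma \ref{ibp} applies to $\langle\Psi'_{\omega'},\Psi_\omega\rangle$ with $A=1$ and $\Delta\gtrsim d^\kappa$. By \eqref{W},
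\[
W_QG=W_QW_{Q'}^*\big(1_{\Omega_{2d}(Q)}W_{Q'}G\big)+O(d^{-N})\qquad\text{on }\Omega_d(Q).
\]
Both transforms are contractions, and $|\Omega_{2d}(Q)|\le d^C$. Hence
\begin{equation}\label{step}
\E(Q)\le\int_{\Omega_{2d}(Q)}|W_{Q'}G|^2+O(d^{-N}).
\end{equation}

Sum \eqref{step} over the children $Q$ of $Q'$. We get $\E(Q')$, plus the contribution of those $\omega$ that lie in $\Omega_{2d}(z)\cap\Omega_{2d}(z')$ with $z$ and $z'$ in different children. For such $\omega$,
\begin{equation}\label{tangent}
d^{1-\kappa}\le|z-z'|\lesssim d,\qquad|h_z-h_{z'}|(\theta_0)\lesssim d^{2\kappa},\qquad|\nabla(h_z-h_{z'})(\theta_0)|\lesssim d^{1/2+\kappa}.
\end{equation}
Let $\mathcal T$ be the set of $(z,\theta_0)\in P_1\times\Theta$ for which \eqref{tangent} holds with some $z'\in P_1$. By \eqref{W}, the extra contribution, summed over all $Q'$, is $O(d^{(n+1)\kappa}|\mathcal T|)$.

Cover the pairs $(z,z')$ in \eqref{tangent} by Whitney products of cubes. Each product consists of two cubes of the same side $d'$, with $d^{1-\kappa}\lesssim d'\lesssim d$, at distance at least $d'$ and comparable to $d'$. Each cube occurs in $O(1)$ products. Rescale one product by $d'$, so that the functions $h_z$ become a family \eqref{H} with $\ell=d'/\ld$.

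Then \eqref{tangent} makes $z'$ a partner of $(z,\theta_0)$ for $\delta=Cd^{3\kappa}/d'\le d^{-1/2}$. A rescaled ball of radius $r\ge\delta$ contains at most $urd'\le Cd^{4\kappa}r/\delta\le\delta^{-\beta}r/\delta$ points. Proposition \ref{tan} now gives $|\mathcal T|\lesssim d^{-\beta/2}(\log d)\#P$, and \eqref{mono} follows.
\end{proof}

\begin{lemma}\label{uset}
Assume $({\rm M}_{p_0})$ and fix $\e>0$. Let $u_0(\e)\le u\le\ld^{\kappa/13}$ and $u^{-1/p_0}\le\alpha\le1$. Suppose that $f\in L^2$, that $\|f\|_\infty\le\ld^{-m/2}$, and that $|Tf|\ge\alpha$ on a $u$-set $P$. Then
\[
\#P\lesssim u^\e\alpha^{-p_0}\|f\|_2^2 .
\]
\end{lemma}
\begin{proof}
The function $G$ in \eqref{TG} is admissible. Apply Lemma \ref{energy} with a dyadic $D\approx u^{3/\kappa}$, so that $D\le\ld^{1/4}$. Fix a cube $Q$ of side $D$. Put $G^Q(\theta,s)=G(\theta,s+h_{z_Q}(\theta))$, and define $\gamma$ and $X$ using $z_0=z_Q/\ld$. This shear turns $W_Q$ into the transform with reference function $0$. It turns $\Omega_D(Q)$ into a set $\Omega\subset\{|s_0|+|\xi_0|\le CD\}$.

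Let $z=z_Q+x\in P_1\cap Q$. The function $h_z-h_{z_Q}-x\cdot\gamma$ is $O(D^2/\ld)$, together with its derivatives. Since $\partial_sG$ is the convolution of $G$ with a fixed Schwartz function, the fundamental theorem of calculus and \eqref{B} give $Tf(z)=XG^Q(x)+O(D^2/\ld)$. By \eqref{W} and Lemma \ref{ibp}, the packets outside $\Omega$ contribute $O(D^{-N})$ to $XG^Q(x)$. Thus $|XG^Q_\Omega(x)|\ge\alpha/2$.

The function $XG_\Omega^Q$ is bounded by $D^C$, and its Fourier transform is supported in a fixed compact set. So its $\ell^{p_0}$ norm on these $1$-separated points is controlled by its $L^{p_0}$ norm on $B(0,CD)$, up to $O(D^{-N})$. By $({\rm M}_{p_0})$, for any $\e'>0$,
\[
\alpha^{p_0}\#(P_1\cap Q)\lesssim D^{\e'}\E(Q)+D^{-N}.
\]
Summing over $Q$ gives $\alpha^{p_0}\#P\lesssim D^{\e'}\|f\|_2^2+D^{\e'-\kappa}\#P$. Take $\e'=\kappa\min(\e,1)/3$. Then $D^{\e'-\kappa}\lesssim u^{-2}\le\alpha^{p_0}/u$, and the last term can be absorbed.
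\end{proof}

\begin{proof}[Proof of Proposition \ref{removal}]
Let $f\in L^2$ with $\|f\|_\infty\le\ld^{-m/2}$. We claim that
\begin{equation}\label{level}
|\{z\in\ld B:|Tf(z)|>\alpha\}|\lesssim\alpha^{-p_0-\e}\|f\|_2^2,\qquad0<\alpha\le1 .
\end{equation}
Put $u=K\alpha^{-2p_0}$, with $K$ a large constant. If $u>\ld^{\kappa/13}$, then \eqref{level} follows from $({\rm LS}_{p_0})$, because $\ld^{p_0\bar s_{p_0}}\|f\|_{p_0}^{p_0}\le\|f\|_2^2$. Otherwise, let $P$ be a maximal $1$-separated subset of the level set. By Lemma \ref{uset}, it is enough to show that $P$ is a $u$-set.

Suppose that it is not, and take a maximal $u$-set $P_0\subset P$. Then some ball of radius $r$, with $1\le r\lesssim\ld$, contains at least $ur/2$ points of $P_0$. Separation forces $r\gtrsim u^{1/n}$. By Lemma \ref{ker}(b), $|T(f1_{\mathcal N})|\ge\alpha/2$ at these points, for a set $\mathcal N$ with $\|f1_{\mathcal N}\|_2^2\lesssim r$. Lemma \ref{uset} then gives
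\[
ur\lesssim u^{1/4}\alpha^{-p_0}r\le u^{3/4}r .
\]
This is false if $K$ is large, so \eqref{level} holds.

Now take $f=\ld^{-m/2}1_E$ and recall that $|Tf|\lesssim1$. By \eqref{level}, $T$ is of restricted weak type $(p,p)$ with constant $O(\ld^{\bar s_p})$ for every $p>p_0$. Since $\bar s_p$ is affine in $1/p$, Marcinkiewicz interpolation completes the proof.
\end{proof}

\section{From the square function to the local estimate}\label{S5}
In this section $k=0$, $d=D\le\ld^{1/4}$ and $w=D^{1/2}$. All $\omega$ satisfy $|s_0|+|\xi_0|\le CD$. We put $L=D^{2\e}$ and write $\lessapprox$ for an inequality with a loss of $D^{C\e}$.

Let $\{\chi_\tau\}$ be a smooth partition of unity in $\theta$ at scale $1/w$, and let $\mathbf w_D(x)=(1+|x|/D)^{-N_0}$, with $N_0$ as large as we like. The square function estimate is
\begin{equation}\tag{SF$_p$}
\|Xg\|_{L^p(B(0,CD))}\lesssim D^\e\Big\|\Big(\sum_\tau|X(\chi_\tau g)|^2\Big)^{1/2}\Big\|_{L^p(\mathbf w_D)}+D^{-N}\|g\|_2,
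\end{equation}
for $g$ with spectrum in $[\frac18,8]$. Note that $Xg$ is a free wave with frequencies on the cone $\{\rho\gamma(\theta)\}$.

For $n=2$ and $p=4$, this is the theorem of \cite{GWZ}, extended to general cones in \cite[Theorem 1.6]{GLMX}. Its constant depends only on the curvature and derivative bounds in \cite[\S2.2]{GLMX}, so it is uniform in $z_0$. Since \eqref{R3} also holds in this case, the next proposition yields $({\rm M}_4)$ for $n=2$.

\begin{proposition}\label{sf}
Let $2<p\le4$. Then $({\rm SF}_p)$ and \eqref{R3} imply $({\rm M}_p)$.
\end{proposition}

We need two lemmas about the plates
\[
\Pi_\omega=\{(\theta,s):|\theta-\theta_0|\le1/w,\ |s-k_\omega(\theta)|\le L\}.
\]

\begin{lemma}\label{carl}
If $G$ is admissible, then $\int_{\Omega}|WG|^2\lesssim\big|\bigcup_{\omega\in\Omega}\Pi_\omega\big|+D^{-N}$ for every measurable $\Omega$.
\end{lemma}
\begin{proof}
Convolve $G$ in $\theta$ with a bump function at scale $D^{-2}$ that has integral one and many vanishing moments. By \eqref{B}, the result $G^\flat$ is bounded. Each $\theta$-derivative of $\Psi_\omega$ costs only $O(D)$, so \eqref{B} also gives $WG=WG^\flat+O(D^{-N})$. For $\omega\in\Omega$, restricting $G^\flat$ to the union of the plates changes $WG^\flat(\omega)$ by $O(D^{-N})$. Now use that $W$ is a contraction.
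\end{proof}

The second lemma is a version of C\'ordoba's maximal theorem \cite{Co}.

\begin{lemma}\label{nik}
Let $\mathcal Mg(\theta,s)$ be the supremum of the averages of $|g|$ over the plates containing $(\theta,s)$. Then $\|\mathcal Mg\|_r\lesssim(\log D)\|g\|_r$ for $2\le r\le\infty$.
\end{lemma}
\begin{proof}
It suffices to treat $r=2$ and $g\ge0$. After dilating $\theta$ and $s$, we have $\mathcal Mg\lesssim\sup_{|\xi|\lesssim D}|A_\xi g|$. Here $A_\xi$ has multiplier $b_1(\vartheta+\rho\xi)b_2(\rho)$, with $b_1,b_2\in C_c^\infty$ and $(\vartheta,\rho)$ dual to $(\theta,s)$. Split $g$ into $O(\log D)$ pieces $g_j$, with $|\rho|\approx2^{-j}$ for $1\le2^j<D$ and $|\rho|\lesssim2^{-j}$ for $2^j\approx D$. Sobolev embedding on cubes of side $2^j$ gives
\[
\sup_{|\xi|\lesssim D}|A_\xi g_j|^2\lesssim2^{-jm}\sum_{|\mu|\le m}\int_{|\xi|\lesssim D}|(2^j\partial_\xi)^\mu A_\xi g_j|^2\dif\xi .
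\]
The multipliers on the right are bounded. For fixed $(\vartheta,\rho)$, they vanish outside a set of $\xi$ of measure $O(2^{jm})$. Plancherel's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sf}]
Since $|X(\chi_\tau G_\Omega)|\le D^C$, the weight $\mathbf w_D$ lets us restrict to $|x|\le D^{1+\e}$. For such $x$, let $\Omega(x,\tau)$ be the set of $\omega$ with
\[
\operatorname{dist}(\theta_0,\operatorname{supp}\chi_\tau)\le1/w,\qquad|s_0-x\cdot\gamma(\theta_0)|\le L,\qquad|\xi_0-\nabla(x\cdot\gamma)(\theta_0)|\le Lw .
\]
This set has measure $O(L^n)$. Lemma \ref{ibp} with $A=D^\e$ gives
\begin{equation}\label{loc}
X(\chi_\tau G_\Omega)(x)=\int_{\Omega\cap\Omega(x,\tau)}WG(\omega)\,X(\chi_\tau\Psi_\omega)(x)\dif\omega+O(D^{-N}).
\end{equation}
Apply $({\rm SF}_p)$, and use the Cauchy--Schwarz inequality in \eqref{loc}. Then use \eqref{R3}, which extends to functions with values in a Hilbert space by the Marcinkiewicz--Zygmund theorem. Up to $O(D^{-N})$, we obtain
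\begin{align*}
\|XG_\Omega\|^2_{L^p(B(0,CD))}
&\lessapprox\Big\|\int_\Omega|WG(\omega)|^2\sum_\tau|X(\chi_\tau\Psi_\omega)|^2\dif\omega\Big\|_{L^{p/2}(B(0,D^{1+\e}))}\\
&\lessapprox\Big\|\int_\Omega|WG(\omega)|^2|\Psi_\omega|^2\dif\omega\Big\|_{p/2}.
\end{align*}

Pair the last function with $g\ge0$, where $\|g\|_r=1$ and $r=(p/2)'\ge2$. Let $g_\omega$ be the average of $g$ over $\Pi_\omega$. Then $g_\omega\le D^C$ and $\int|\Psi_\omega|^2g\lessapprox g_\omega+D^{-N}$. If $g_\omega>t$, then $\Pi_\omega\subset\{\mathcal Mg>t\}$. Put $\E=\int_\Omega|WG|^2$. By Lemmas \ref{carl} and \ref{nik},
\[
\int_\Omega|WG|^2g_\omega\dif\omega\lesssim\int_0^\infty\min\big(\E,|\{\mathcal Mg>t\}|\big)\dif t+D^{-N}\lesssim\E^{2/p}\log D+D^{-N}.
\]
This is $({\rm M}_p)$.
\end{proof}

\section{Adding up the dyadic frequencies}\label{S6}
Assume the conclusion of Proposition \ref{removal}, and fix $p>p_0$. We show that \eqref{local} is bounded on $L^p$ for $\sigma=\sigma_p$. For $n=2$ we have $({\rm LS}_4)$ and $({\rm M}_4)$, so this will prove Theorem \ref{T1}.

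Apart from a harmless low-frequency term, \eqref{local} equals $\sum_jF_j$, where $F_j=2^{jn/p}S_jf_j$. Here $f_j$ are Littlewood--Paley pieces of $f$, and
\[
S_jf(z)=2^{-jm/2}\int e^{i\phi(z,\eta)}b_j(z,2^{-j}\eta)\widehat f(\eta)\dif\eta,
\]
with $b_j$ bounded in $C_c^\infty$ and supported in $\{z\in B,\ \theta\in\frac14\Theta,\ \frac12\le\rho\le2\}$. Take $a=1$ for these $\eta$. Expand $b_j$ in a Fourier series in $z$; the coefficients are $L^p$ multipliers with rapidly decreasing norms. Rescaling Proposition \ref{removal} then gives
\begin{equation}\label{Sj}
\|S_j\|_{L^{p_1}\to L^{p_1}}+\|2^{-j}\nabla S_j\|_{L^{p_1}\to L^{p_1}}\lesssim2^{-jn/p_1}\qquad\text{for all }p_1>p_0 .
\end{equation}

Let $\mathbb E_i$ denote averaging over the dyadic cubes of side $2^{-i}$ in $\R^{n+1}$. We claim that, for some $c>0$ and all $l\in\mathbb Z$,
\begin{equation}\label{osc}
\big\|\mathbb E_{j-l}|F_j-\mathbb E_{j-l}F_j|\big\|_p\lesssim2^{-c|l|}\|f_j\|_p .
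\end{equation}
For $l\le0$ this follows from Poincar\'e's inequality and \eqref{Sj}.

Let $l>0$, let $\|f\|_\infty\le1$, and let $Q$ be a cube of side $2^{l-j}$. Lemma \ref{ker}(b), rescaled, provides a set $\mathcal N$ with
\[
|\mathcal N|\lesssim\min(2^{l-j},1),\qquad|S_j(f1_{\mathcal N^c})|\lesssim2^{-N\min(l,j)}\quad\text{on }Q .
\]
Recall that $S_jf$ is supported in $B$. So the average of $|S_j(f1_{\mathcal N^c})|$ over $Q$ is $O(2^{-l})$. By \eqref{Sj}, the average of $|S_j(f1_{\mathcal N})|$ is at most
\[
C|Q|^{-1/p}2^{-jn/p}|\mathcal N|^{1/p}\lesssim2^{-ln/p}.
\]
Thus $f\mapsto\mathbb E_{j-l}|S_jf|$ has norm $O(2^{-cl})$ on $L^\infty$. It has norm $O(2^{-jn/p_1})$ on $L^{p_1}$ for $p_0<p_1<p$. Interpolation gives \eqref{osc}.

The dyadic sharp function of any finite sum $\sum_jF_j$ is at most $\sum_l\sup_j\mathbb E_{j-l}|F_j-\mathbb E_{j-l}F_j|$. By the Fefferman--Stein inequality \cite{FS} and \eqref{osc},
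\[
\Big\|\sum_jF_j\Big\|_p\lesssim\sum_l2^{-c|l|}\Big(\sum_j\|f_j\|_p^p\Big)^{1/p}\lesssim\|f\|_p ,
\]
since $p\ge2$. This completes the proof of Theorem \ref{T1}.

\section{The higher dimensional cases}\label{S7}
In view of (a), (c) and (d), Theorem \ref{T2} follows from Proposition \ref{removal} and Section \ref{S6} once $({\rm M}_p)$ is verified at the corresponding exponents. We keep the notation of Section \ref{S5}. Note that $\|G_\Omega\|_2^2\le\E=\int_\Omega|WG|^2$.

\subsection{Proof of (i)}
Let $p=q_n$. The decoupling theorem of Bourgain and Demeter, in the uniform form for general cones stated in \cite[Theorem 2.1]{BHS}, gives
\[
\|Xg\|_{L^p(B(0,CD))}^p\lesssim D^{1+\e}\sum_\tau\|X(\chi_\tau g)\|_{L^p(\mathbf w_D)}^p .
\]
By \eqref{loc} and \eqref{W}, $|X(\chi_\tau G_\Omega)|\lessapprox D^{-m/2}$ for $|x|\le D^{1+\e}$. By Plancherel's theorem,
\[
\sum_\tau\|X(\chi_\tau G_\Omega)\|^2_{L^2(\mathbf w_D)}\lesssim D\,\E .
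\]
Since $m(p-2)/2=2$, we obtain $({\rm M}_p)$.

\subsection{Proof of (ii)}
Let $p>p_*(n)$. Choose linear coordinates $x=(x',t)$ in which the cone $\{\rho\gamma(\theta)\}$ is a graph. Then $XG_\Omega$ is the free wave with datum $g=XG_\Omega(\cdot,0)$, and $\|g\|_2^2\lesssim\E$. The wave packet density estimate of \cite{GHLW} for odd $n$, and of \cite[Theorem 2.3]{Wa1} for even $n$, states that
\[
\|XG_\Omega\|^p_{L^p(B(0,CD))}\lesssim D^{m(p/2-1)+\e}\|g\|_2^2\,\mathcal W^{p-2},\qquad\mathcal W^2=\sup_{I,V}\frac1{|V|}\sum\|g_T\|_2^2 .
\]
Here $I$ runs over caps of radius $\varsigma\in[D^{-1/2},1]$, and $V$ over the $D\varsigma^2\times D\varsigma\times\dots\times D\varsigma$ boxes whose short side has the direction of $I$. The sum is over the wave packets $g_T$ at scale $D$ with direction in $I$ and base in $V$. The constant is uniform over normalized phases, and hence in $z_0$ once $B$ and $\Theta$ are small.

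Up to $O(D^{-N})$, the sum is bounded by a constant times
\[
\sum_{\tau\subset CI}\int_{LV}|X(\chi_\tau G_\Omega)(x',0)|^2\dif x' .
\]
The region $|x'|>D^{1+\e}$ is negligible by Lemma \ref{ibp}. In the remaining region, \eqref{loc} lets us replace $\Omega$ by its intersection with the union of the sets $\Omega((x',0),\tau)$ that occur.

The plates $\Pi_\omega$ of this smaller set lie over $CI$, within $O(L^2D\varsigma^2)$ of a single graph $s=x_0\cdot\gamma(\theta)$. By Plancherel's theorem and Lemma \ref{carl}, the sum is $\lessapprox D\varsigma^{m+2}=D^{-m}|V|$. Hence $\mathcal W^2\lessapprox D^{-m}$, and $({\rm M}_p)$ follows.

\subsection{Proof of (iii)}
Let $p=2n/(n-1)$. For the Euclidean phase, $\gamma(\theta)=(\theta,1,\sqrt{1+|\theta|^2})$ for every $z_0$. The estimate $({\rm SF}_p)$ is the localized form of Temur's square function estimate for the light cone \cite[Theorem 1]{Te}, which he deduces from \cite{OA}.

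To obtain \eqref{R3}, apply Lemma \ref{radon} to the family of spheres
\[
\tilde h(x,t,\theta)=x_n+\sqrt{t^2-|x'-\theta|^2}
\]
near $(x,t)=(0,\frac32)$. The associated operators have the canonical relations of the two half-wave propagators, so the hypothesis of that lemma holds by (d). At $(0,\frac32)$ we have $\nabla_{x,t}\tilde h=\gamma(\theta/\sqrt{9/4-|\theta|^2})$. A change of variable in $\theta$ therefore gives \eqref{R3}, and Proposition \ref{sf} gives $({\rm M}_p)$.

This proves (iii) on compact sets. The global estimate follows from translation invariance, since the kernel of the high-frequency part decays rapidly for $|x-y|\ge3$ and the low-frequency part has an integrable kernel.

\subsection{What remains open}
The range in (iii) is optimal, because a logarithmic loss is necessary at $p=2n/(n-1)$; see \cite[\S1.2]{Wa2}. For odd $n$, the thresholds in (i) and (ii) cannot be lowered, by the examples in \cite[Proposition 1.3]{BHS} and \cite{MiS}. For even $n\ge4$, the conjectured thresholds are $2(n+2)/n$ and $2+8/(3n-2)$. We do not reach them, and they remain open even with an $\e$-loss. Proposition \ref{removal} shows that proving $({\rm LS}_p)$ and $({\rm M}_p)$ at those exponents would give the endpoint order for all larger $p$.

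\end{document}
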